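\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage{microtype,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Be}{\mathcal B_e}
\newcommand{\A}{\mathcal A}
\newcommand{\UU}{\mathcal U}
\newcommand{\Fd}{F^{\mathrm{der}}}
\newcommand{\Fsp}{F_{\mathrm{sp}}}
\newcommand{\For}{F_{\mathrm{or}}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
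\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\op}{\mathrm{op}}
\title[Lusztig's conjecture on based rings]{The two-sided cells that satisfy Lusztig's conjecture on based rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine all two-sided cells, in the extended affine Weyl group of any simply connected simple complex group, for which Lusztig's conjectural description of the asymptotic ring is correct. We do this both for the finite set predicted by Lusztig and for an arbitrary finite set. The two answers differ for exactly one family of orbits, in the symplectic groups. We also prove that the asymptotic ring is a matrix ring over the representation ring of the reductive centralizer if and only if the centralizer is connected modulo the center and its identity component has simply connected derived subgroup. This extends the theorem of Xie and Zhou on the second lowest cell to its largest possible range.
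\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Fix a simply connected simple complex group $G$, with center $Z$, maximal torus $T$ and Weyl group $W_0$, and put $W=W_0\ltimes X^*(T)$. Lusztig attached a two-sided cell of $W$ to each nilpotent element $e$ of the Lie algebra \cite{Lus89}. We write $J_e$ for the asymptotic ring of this cell \cite{Lus87}, with its basis $\{t_w\}$. Let $\Be$ be the Springer fiber, let $F=Z_G(e,h,f)$ be the centralizer of an $\mathfrak{sl}_2$-triple through $e$, and let $\Fd=[F^\circ,F^\circ]$.

For a finite $F$-set $Y'$, convolution of equivariant vector bundles makes $K_F(Y'\times Y')$ a based ring. Lusztig conjectured that $J_e$ has this form \cite[10.5]{Lus89}. He later predicted that $Y'$ is the set $Y=Y_e$ indexing the canonical basis in the $K$-theory of $\Be$; see \cite[0.3]{Lus17}. Bezrukavnikov and Ostrik \cite{BO04} proved a version in which each stabilizer $F_y$ carries a central extension $\widetilde F_y$ by $\Gm$. There are thus three statements, each implying the next.
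\begin{itemize}
\item[(L1)] The extension $\widetilde F_y$ splits for every $y\in Y$.
\item[(L2)] $J_e\simeq K_F(Y\times Y)$ as based rings.
\item[(L3)] $J_e\simeq K_F(Y'\times Y')$ as based rings, for some finite $F$-set $Y'$.
\end{itemize}

Xi proved the conjecture for the lowest cell and in type $A$ \cite{Xi90,Xi02}. Xie and Zhou \cite{XZ26} recently proved it for the second lowest cell in all types, and Parkinson \cite{Par26} gave an explicit isomorphism for that cell when $G$ is symplectic. On the other hand, the conjecture fails for Jordan type $(2,2,2)$ in $\Sp_6$ \cite{BDD23,QX23}. Hoang \cite{Hoa24} determined $Y$ together with its extensions for partitions with at most four rows, working mainly in type $C$. We decide all three statements for every $G$ and every $e$.

\begin{theorem}\label{thm:main}
Statements \textup{(L1)} and \textup{(L2)} are equivalent. They hold in the following cases and in no others.
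\begin{enumerate}
\item $G$ has type $A_n$, $G_2$ or $E_6$.
\item $G=\Sp_{2n}$, and the Jordan type of $e$ has at most two even parts, counted with multiplicity.
\item $G=\Spin_n$, and either $e$ has no odd parts or the multiplicities of its distinct odd parts form, in some order, one of the sequences
\[
 (m),\quad(m,1),\quad(2m,2),\quad(2m,1,1),\quad(1,1,1),\quad(1,1,1,1),\quad(2,2,2),
\]
where $m\geq1$.
\item $G$ has type $F_4$, $E_7$ or $E_8$, and $e$ lies in none of these fifteen orbits:
\[
\begin{array}{ll}
F_4:& A_1+\widetilde A_1,\ \ B_3;\\
E_7:& A_2+2A_1,\ \ A_3+A_2+A_1,\ \ D_5(a_1)+A_1;\\
E_8:& A_2+2A_1,\ \ A_3+A_2,\ \ A_3+A_2+A_1,\ \ D_4(a_1)+A_2,\ \ A_4+2A_1,\\
    & A_4+A_2,\ \ D_5(a_1)+A_1,\ \ A_6,\ \ D_5+A_2,\ \ D_7(a_1).
\end{array}
\]
\end{enumerate}
\end{theorem}

In the exceptional types we prove a criterion that involves only the group $F$ and its subgroup $Z$. The fifteen orbits come from applying it to the published tables of centralizers.

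Allowing another finite set rescues the conjecture for one further family.

\begin{theorem}\label{thm:weak}
Statement \textup{(L3)} holds if and only if either \textup{(L1)} holds, or $G=\Sp_{2n}$ and the even parts of $e$ are pairwise distinct.
\end{theorem}

For example, the cell of Jordan type $(6,4,2)$ in $\Sp_{12}$ satisfies (L3) but not (L2).

Xie and Zhou showed that for the minimal orbit $F=F^\circ Z$ and $\Fd$ is simply connected, and deduced that $J_e$ is a matrix ring over the representation ring $R(F)$ \cite[Theorems~1.2 and~1.3]{XZ26}. These two conditions are in fact necessary and sufficient for every orbit.

\begin{theorem}\label{thm:matrix}
The based ring $J_e$ is isomorphic to $\Mat_N(R(F))$ for some $N$ if and only if $F=F^\circ Z$ and $\Fd$ is simply connected. In that case $N=\chi(\Be)$ is the number of left cells.
\end{theorem}

The sufficiency is close to \cite[Corollary~5.3]{XZ26}; the necessity is new. Like those of \cite{XZ26}, our results do not say which vector bundle corresponds to a given element of the cell.

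The proofs start from the fact that commutators in $\widetilde F_y$ can be seen in the homology of the fixed loci $\Be^s$. Forms of this fact occur in \cite{BKK23,Hoa24}. We also follow Hoang in using a diagonal $2$-group and the Springer correspondence to restrict the possible extensions. There are two new ingredients. The first consists of invariants of based rings that detect the extensions (Propositions~\ref{prop:necessary} and~\ref{prop:rigid}). The second is Theorem~\ref{thm:clifford}, valid for all orbits of the symplectic and orthogonal groups, which says that the extensions are governed by subalgebras of an even Clifford algebra.

Section~\ref{sec:geometry} collects the results we quote. Section~\ref{sec:extensions} gives general criteria, which settle the exceptional groups in Section~\ref{sec:exceptional}. Sections~\ref{sec:clifford}--\ref{sec:spin} treat the classical groups, and Section~\ref{sec:proof} assembles the theorems.

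\section{The finite set and the asymptotic ring}\label{sec:geometry}

\subsection{The noncommutative Springer resolution}
Let $H$ be a reductive group, possibly disconnected. By an \emph{$H$-algebra} we mean a finite-dimensional semisimple algebra $B$ with an algebraic action of $H$. The group $H$ permutes the set $\Irr(B)$ of simple modules. The projective action of a stabilizer $H_y$ on the module $y$ defines a central extension $\widetilde H_y$ by $\Gm$. These data determine $B$ up to equivariant Morita equivalence, which we denote by $\sim$.

We write $K^H(B)$ for the Grothendieck group of finite-dimensional equivariant $B$-modules. For an $H$-variety $X$, we write $K^H(X;B)$ for that of equivariant coherent $\mathcal O_X\otimes B$-modules.

Let $\A=\End(\mathcal E)$ be the noncommutative Springer resolution \cite[Section~1.5]{BM13}. We tensor the $Z$-isotypic summands of $\mathcal E$ with suitable representations of $G$, so that $Z$ acts trivially on $\A$. This changes $\A$ only by an equivariant Morita equivalence. Let $\Lambda_e$ be the fiber of $\A$ at $e$ modulo its radical, and let $Y=\Irr(\Lambda_e)$. Then $F^\circ Z$ fixes every $y\in Y$, and the lifts of $Z$ are central in $\widetilde F_y$.

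\begin{theorem}\label{thm:input}
The following statements hold.
\begin{enumerate}
\item As a based ring, $J_e$ is the Grothendieck ring of $F$-equivariant $\Lambda_e$-bimodules.
\item Some point $y_0\in Y$ is fixed by $F$ and has split extension.
\item For a reductive group $H$ with a homomorphism to $F$, and an $H$-algebra $B$, there is an isomorphism
\[
 K^H(\Be;B)\simeq K^H(B\otimes\Lambda_e).
\]
It commutes with tensoring by equivariant bimodules in the variable $B$. For $B=\C$ it commutes with the centralizer in $F$ of the image of $H$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem~4]{BO04}, with the finite set identified as in \cite[Section~2.5]{BDD23}; see also \cite[Proposition~8.25]{BL20}. The point in (2) corresponds to the canonical left cell, or to the summand $\mathcal O$ of $\mathcal E$. Part (3) follows by d\'evissage from the derived equivalence of \cite{BM13}, which is given by an equivariant bundle and is linear over the nilpotent cone. It holds for any connected reductive group in place of $G$.

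The summands of $1\in J_e$ correspond to the $F$-orbits $O\subset Y$, and also to the left cells. They cut $J_e$ into \emph{blocks} $J_{O,O'}$. An isomorphism of based rings respects the blocks and the anti-involution $b\mapsto b^*$.

We have $J_{y_0,y_0}=R(F)$. For $y\in O$, the basis elements $b$ of $J_{y_0,O}$ correspond to the irreducible representations $\pi$ of $\widetilde F_y$ on which $\Gm$ acts tautologically, and
\begin{equation}\label{eq:bb}
 bb^*=\Ind_{F_y}^F(\pi\otimes\pi^*)\in R(F).
\end{equation}

\subsection{Fixed points}
For commuting $s,t\in F_y$, let $\beta_y(s,t)\in\Gm$ be the commutator of their lifts. Homology has complex coefficients.

\begin{proposition}\label{prop:character}
Let $s\in F$ be semisimple. Then $H_*(\Be^s)$ is a direct sum of lines indexed by $Y^s$, and $Z_F(s)$ permutes these lines as it permutes $Y^s$. An element $t$ fixing $y$ acts on the corresponding line by $\beta_y(s,t)^{\pm1}$, the sign being a fixed convention.
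\end{proposition}

\begin{proof}
Let $H$ be the closure of $\langle s\rangle$. Apply Theorem~\ref{thm:input}(3) with $B=\C$, and specialize $R(H)$ at $s$. By the localization theorem, the left side becomes $K(\Be^s)\otimes\C$. The variety $\Be^s$ is a disjoint union of copies of the Springer fiber of $e$ in the connected group $Z_G(s)$. So this space is $H_*(\Be^s)$, by \cite{DLP88}.

On the right side, an $H$-orbit with more than one point contributes zero. If $H$ fixes $y$, its preimage $\widetilde H$ in $\widetilde F_y$ is commutative. The characters of $\widetilde H$ that are tautological on $\Gm$ span a free $R(H)$-module of rank one, which specializes to a line. Conjugation by $t$ multiplies their values at a lift of $s$ by $\beta_y(s,t)^{\pm1}$.
\end{proof}

For $s=1$ we obtain $H_*(\Be)\simeq\C[Y]$. This gives the known formula $\dim H_*(\Be)^F$ for the number of left cells. Since $\C[Y^s]\subset\C[Y]$, we also obtain a test for (L1).

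\begin{corollary}\label{cor:test}
If \textup{(L1)} holds, then $H_*(\Be^s)$ embeds in $H_*(\Be)$ as a $Z_F(s)$-module, for every semisimple $s\in F$.
\end{corollary}

\subsection{The Springer correspondence}\label{sec:springer}
Let $V$ be a symplectic or orthogonal space, with isometry group $I(V)$, and let $e$ be a nilpotent element of its Lie algebra. Write $V=\bigoplus_jV_j\otimes U_j$, where $V_j$ is the simple $\mathfrak{sl}_2$-module of dimension $j$. The space $U_j$ is orthogonal if $V$ is symplectic and $j$ is even, or if $V$ is orthogonal and $j$ is odd. Otherwise $U_j$ is symplectic.

List the parts $j$ with orthogonal $U_j$, with multiplicity, as $\mu_1\leq\dots\leq\mu_k$. A \emph{run} is a maximal set of indices on which $\mu$ is constant. If the runs have lengths $m_1,\dots,m_r$, then
\[
 Z_{I(V)}(e,h,f)=\Or_{m_1}\times\dots\times\Or_{m_r}\times\Fsp,
\]
where $\Fsp$ is a product of symplectic groups.

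Let $\Gamma=\{\pm1\}^k$ be the diagonal subgroup of $\prod\Or_{m_i}$. We identify both its elements and its characters with subsets of $\{1,\dots,k\}$, by means of the pairing $(-1)^{|s\cap\rho|}$. Let $\Gamma^+$ be the subgroup of subsets of even size. Call $\rho$ \emph{balanced} if it is a union of runs and contains equally many odd and even indices.

A representation of the component group occurs in $H_*(\Be)$ exactly when it occurs in the top degree \cite[Section~24]{Lus86}. The explicit Springer correspondence \cite[Sections~12--13]{Lus84}, \cite[Section~13.3]{Car85} therefore gives the following.
\begin{itemize}
\item For $\Sp(V)$, the character $\rho$ occurs in $H_*(\Be)$ if and only if $\rho$ is balanced.
\item For $\SO(V)$, the character $\rho|_{\Gamma^+}$ occurs if and only if $\rho$ or its complement is balanced.
\item For an adjoint exceptional group, every irreducible representation of the component group occurs, except the sign for $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$.
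\end{itemize}

\begin{lemma}\label{lem:faithful}
Let $M$ be a connected reductive group and $e$ a nilpotent element of its Lie algebra. If $t\in Z_M(e)$ acts trivially on the homology of the Springer fiber, then $t\in Z(M)Z_M(e)^\circ$.
\end{lemma}

\begin{proof}
We may assume that $M$ is simple and adjoint. In type $A$ the centralizer is connected, and the exceptional types are covered by the last statement above.

In the remaining types, the characters of the component group are given by the unions of runs that have even size. They are generated by the runs of even length, and by the unions of two runs of odd length with no such run between them. All these generators are balanced.
\end{proof}

\section{Central extensions and based rings}\label{sec:extensions}

\subsection{Elementary splitting criteria}

\begin{lemma}\label{lem:basic}
Let $\widetilde H$ be a central extension of a reductive group $H$ by $\Gm$.
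\begin{enumerate}
\item It splits if and only if $\Gm\cap[\widetilde H,\widetilde H]=1$. It splits if it does so over a family of finite-index subgroups whose indices have no common divisor greater than $1$.
\item It splits over every torus in $H$. If $K$ is a normal, simply connected, semisimple subgroup, it is pulled back from $H/K$.
\item If $H=K\times H_1$, with $K$ connected and $H_1$ finite, and it splits over $K$, then it is pulled back from $H_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A splitting amounts to a character of $\widetilde H$ that is the identity on $\Gm$. The abelianization of $\widetilde H$ is diagonalizable, which gives the first criterion. Inducing such a character from a subgroup of index $n$ and taking the determinant gives a character restricting to $\lambda\mapsto\lambda^n$. This gives the second criterion.

Part (2) follows from \cite[Lemma~3.3]{XZ26}: the splitting over $K$ is unique, so its image is normal. In (3), the commutator with a lift of an element of $H_1$ is a character of $K$ of finite order. It is therefore trivial, and the lift of $K$ is again normal.
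\end{proof}

Put $F'=F/\Fd$ and $T'=F^\circ/\Fd$. The group $T'$ is a torus, and we also write $Z$ for the image of $Z$ in $F'$. Consider two conditions.
\begin{itemize}
\item[(G1)] $\Fd$ is simply connected.
\item[(G2)] $Z_{T'}(s)\subset\langle s\rangle\, Z\, Z_{T'}(s)^\circ$ for every $s\in F'$ of finite order.
\end{itemize}

\begin{proposition}\label{prop:sufficient}
Assume \textup{(G1)} and \textup{(G2)}. If $F_y/F^\circ Z$ is cyclic or isomorphic to $S_3$, then $\widetilde F_y$ splits.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(1) it suffices to treat a subgroup of $F_y$ that contains $F^\circ Z$ with cyclic quotient. By Lemma~\ref{lem:basic}(2) we may divide by $\Fd$. We then have an extension $\widetilde H$ of $H=\langle s\rangle T'Z$, where $s$ has finite order and the lifts of $Z$ are central.

The preimage of $T'Z$ is commutative and normal. Hence $[\widetilde H,\widetilde H]$ consists of the commutators of a lift of $s$ with lifts of elements $t\in T'$. Such a commutator lies in $\Gm$ exactly when $t\in Z_{T'}(s)$.

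Taking the commutator with a lift of $s$ defines a character of $Z_H(s)$. It is trivial on $s$ and on $Z$. It has finite order, so it is also trivial on $Z_{T'}(s)^\circ$. By (G2) it is trivial on $Z_{T'}(s)$, and so $\Gm\cap[\widetilde H,\widetilde H]=1$.
\end{proof}

\subsection{An obstruction}
We need a standard fact from the theory of almost commuting elements; compare \cite{BFM02}.

\begin{lemma}\label{lem:alcove}
Let $K$ be a compact, simply connected, semisimple group, let $\alpha$ be an automorphism, and let $c\in Z(K)$. There are $g,g'\in K$ with $g'c\,\alpha(g)g'^{-1}=g$.
\end{lemma}

\begin{proof}
The space of conjugacy classes of $K$ is a product of simplices. The self-map induced by $g\mapsto c\,\alpha(g)$ therefore has a fixed point.
\end{proof}

\begin{proposition}\label{prop:necessary}
Assume \textup{(L3)}. Then every semisimple $s\in F$ satisfies
\begin{equation}\label{eq:star}
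 Z_{F^\circ}(s)\subset\langle s\rangle\,Z\,Z_F(s)^\circ .
\end{equation}
Moreover, \textup{(G1)} and \textup{(G2)} hold.
\end{proposition}

\begin{proof}
Call a basis element $b$ \emph{bounded} if the powers of $bb^*$ involve only finitely many basis elements. Every block of $K_F(Y'\times Y')$ contains a bounded element, namely the trivial line bundle on an orbit. Indeed, $F^\circ$ acts trivially on the fibers of all the bundles that then occur.

By (L3) the same is true of each block $J_{y_0,O}$. For a bounded element, the representation \eqref{eq:bb} has finite image, so the lifts of $F^\circ$ act on $\pi$ by scalars. Thus $\beta_y(s,t)=1$ whenever $t\in F^\circ$. By Proposition~\ref{prop:character}, $Z_{F^\circ}(s)$ acts trivially on $H_*(\Be^s)$. Applying Lemma~\ref{lem:faithful} to $M=Z_G(s)$, we get
\[
 Z_{F^\circ}(s)\subset Z(M)Z_F(s)^\circ.
\]

For \eqref{eq:star} it remains to recall that $Z(M)=\langle s\rangle Z\,Z(M)^\circ$. The Levi subgroup $L=Z_G(Z(M)^\circ)$ has center $Z\,Z(M)^\circ$, and $L/Z(L)$ has at most one simple factor not of type $A$. The image of $s$ in $L/Z(L)$ has semisimple connected centralizer $M/Z(L)$. By Borel--de Siebenthal theory this image is trivial in the factors of type $A$, and it generates the center of $M/Z(L)$. This proves \eqref{eq:star}.

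Suppose that the universal cover of $\Fd$ has an element $c\ne1$ in its kernel. Lemma~\ref{lem:alcove} gives commuting semisimple $s,t\in\Fd$ whose lifts have commutator $c$. The commutator map of $F^\circ$ lifts canonically to this cover. Commutation with $s$ therefore defines a homomorphism from $Z_{F^\circ}(s)$ to the finite kernel. It kills $s$, $Z\cap F^\circ$ and $Z_F(s)^\circ$, but not $t$. This contradicts \eqref{eq:star}, so (G1) holds.

For (G2), fix a maximal compact subgroup of $F$. It suffices to treat commuting elements $s'\in F'$ and $t'\in T'$ in its image. Lift them to $s_1$ and $t_1$ in the compact subgroup, with $t_1\in Z(F^\circ)^\circ$. Then $s_1t_1s_1^{-1}=ct_1$, where $c$ is central in $\Fd$. Apply Lemma~\ref{lem:alcove} to $c$ and to conjugation by $s_1$. The elements $s=g's_1$ and $t=gt_1$ commute and lift $s'$ and $t'$. Projecting \eqref{eq:star} to $F'$ gives $t'\in\langle s'\rangle Z\,Z_{T'}(s')^\circ$.
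\end{proof}

\section{The exceptional groups}\label{sec:exceptional}

In the exceptional types, $F/F^\circ Z$ is trivial, $S_2$ or $S_3$, with two exceptions. For $F_4(a_3)$ we have $F=S_4$, and for $E_8(a_7)$ we have $F=S_5$.

\begin{proposition}\label{prop:exceptional}
If $G$ is exceptional, each of \textup{(L1)}, \textup{(L2)} and \textup{(L3)} is equivalent to the conjunction of \textup{(G1)} and \textup{(G2)}.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:sufficient} and~\ref{prop:necessary}, we only have to prove (L1) for $F_4(a_3)$ and $E_8(a_7)$.

Suppose that $\widetilde F_y$ does not split. The Sylow subgroups of $S_5$ of odd order are cyclic. So the extension does not split over a Sylow $2$-subgroup $P$ of $F_y$, and $P$ is a Klein four-group or is dihedral of order $8$. Hence the center of $P$ contains a double transposition $s$. The group $Z_F(s)$ is dihedral of order $8$, and $P=F_y\cap Z_F(s)$.

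Let $\chi$ be the character of $Z_F(s)$ whose kernel is cyclic of order $4$. Then $P$ is generated by the cyclic group $P\cap\ker\chi$ and one more element $t$. Computing the derived subgroup as in Proposition~\ref{prop:sufficient}, we find that non-splitting means $\beta_y(s,t)\ne1$. Therefore $\beta_y(s,\cdot)=\chi|_P$. By Proposition~\ref{prop:character} and Frobenius reciprocity, $\chi$ occurs in $H_*(\Be^s)$.

By the tables of \cite{Som98}, $Z_G(s)$ is $\Spin_9$ or a half-spin group of type $D_8$, and in it $e$ has Jordan type $(5,3,1)$ or $(7,5,3,1)$. The element $\{1,3\}\in\Gamma^+$ acts by $-1$ on a subspace of dimension $6$, so its lifts have order $4$. The character $\chi$ kills these lifts and the center of $Z_G(s)$. It is therefore the character $\rho=\{1,3\}$. Neither this set nor its complement is balanced, which is a contradiction.
\end{proof}

We now take the structure of $F$ from Alexeevski's tables \cite{Ale05}. For the existence of involutions outside $F^\circ$, see also \cite[Section~3.4]{Som98} and \cite[Section~6]{FJLS17}. Condition (G1) fails exactly for the orbits in Table~\ref{tab:der}.

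\begin{table}[ht]
\centering
\caption{Orbits for which $\Fd$ is not simply connected.}\label{tab:der}
\begin{tabular}{@{}lll@{\qquad}lll@{}}
\toprule
$G$&$e$&$\Fd$&$G$&$e$&$\Fd$\\
\midrule
$F_4$&$A_1+\widetilde A_1$&$\SL_2\times\SO_3$&$E_8$&$A_2+2A_1$&$(\Spin_7\times\SL_2)/\{\pm1\}$\\
$F_4$&$B_3$&$\SO_3$&$E_8$&$A_3+A_2+A_1$&$\SL_2\times\SO_3$\\
$E_7$&$A_2+2A_1$&$\SL_2^3/\{\pm1\}$&$E_8$&$D_4(a_1)+A_2$&$\PGL_3$\\
$E_7$&$A_3+A_2+A_1$&$\SO_3$&$E_8$&$A_4+A_2$&$\SO_4$\\
$E_7$&$D_5(a_1)+A_1$&$\SO_3$&$E_8$&$D_5(a_1)+A_1$&$\SL_2\times\SO_3$\\
&&&$E_8$&$A_6$&$\SO_4$\\
\bottomrule
\end{tabular}
\end{table}

The isogeny types can be checked with lattices. The cocharacter lattice of a maximal torus of $F$ is the annihilator of the roots of the Bala--Carter Levi subgroup, and (G1) says that the coroots of $F^\circ$ span a saturated sublattice of it. For $A_4+A_2$ in $E_8$, for instance, the annihilator has discriminant $15$. The two factors of $F^\circ$ have Dynkin indices $1$ and $15$, so their coroots span a lattice of discriminant $60$, which has index $2$.

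Condition (G2) is automatic if $T'=1$ or $F=F^\circ Z$. The remaining orbits are listed in Table~\ref{tab:torus}.

\begin{table}[ht]
\centering
\caption{Orbits with $T'\neq1$ and $F\neq F^\circ Z$.}\label{tab:torus}
\small
\begin{tabular}{@{}llll@{}}
\toprule
$G$&$e$&Structure of $F'$&(G2)\\
\midrule
$E_6$&$D_4(a_1)$&$T'.S_3$, with $T'$ the torus of $\SL_3$&yes\\
$E_7$&$A_2+A_1$, $A_3+A_2$, $A_4$, $D_5(a_1)$, $E_6(a_1)$&$T'=\Gm$, $Z=\{\pm1\}$&yes\\
$E_7$&$A_4+A_1$&$T'=\Gm^2$, $\langle s^2\rangle Z=\{\pm1\}^2$&yes\\
$E_8$&$A_4+A_1$, $D_7(a_2)$, $E_6(a_1)+A_1$&$T'=\Gm$, $s^2=-1$&yes\\
$E_8$&$A_3+A_2$, $A_4+2A_1$, $D_5+A_2$, $D_7(a_1)$&$T'=\Gm$, $s^2=1$&no\\
\bottomrule
\end{tabular}
\end{table}

In the first row of Table~\ref{tab:torus}, $S_3$ permutes the diagonal entries and $Z$ is the group of scalars. A transposition has connected fixed subgroup, and a $3$-cycle has fixed subgroup $Z$. In the other rows $F'/T'$ has order $2$, and any $s\in F'\setminus T'$ inverts $T'$. There (G2) says that the $2$-torsion of $T'$ lies in $\langle s^2\rangle Z$. This gives the last column.

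\section{Clifford algebras and Springer fibers}\label{sec:clifford}

We use the notation of Section~\ref{sec:springer}. The order of the indices plays no role in this section.

A $\Gamma$-algebra is an algebra graded by subsets of $\{1,\dots,k\}$. Call it \emph{Clifford-commutative} if all its degrees have even size and
\[
 xx'=(-1)^{|\rho\cap\rho'|}x'x
\]
for homogeneous $x,x'$ of degrees $\rho,\rho'$. The even part of the Clifford algebra on generators of degrees $\{1\},\dots,\{k\}$ is an example. A $\Gamma$-algebra is \emph{of Clifford type} if it is Morita equivalent to a Clifford-commutative one.

By the graded Wedderburn theorem, every $\Gamma$-algebra is Morita equivalent to a product of graded division algebras. These are twisted group algebras of groups of characters of $\Gamma$, and they are unique up to isomorphism. The algebra is of Clifford type exactly when they are all Clifford-commutative.

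Let $X_e$ be the variety of complete isotropic flags in $V$ that are stable under $e$. Usually $X_e=\Be$, and we put $\Lambda(e)=\Lambda_e$. If $V$ is orthogonal of positive even dimension, the variety of complete isotropic flags has two components. In that case we define $\Lambda(e)$ from the algebra obtained by inducing $\A$ from $\SO(V)$ to $\Or(V)$, so that $\Lambda(e)=\Ind_{\Gamma^+}^{\Gamma}\Lambda_e$ when $k>0$. In all cases Theorem~\ref{thm:input}(3) holds for $X_e$, $\Lambda(e)$ and the group $Z_{I(V)}(e,h,f)$.

\begin{theorem}\label{thm:clifford}
The $\Gamma$-algebra $\Lambda(e)$ is of Clifford type.
\end{theorem}

\subsection{Good varieties}
Call a $\Gamma$-variety $X$ \emph{good} if there is an algebra $C$ of Clifford type and, for every $\Gamma$-algebra $B$, a surjection
\[
 K^\Gamma(B\otimes C)\longrightarrow K^\Gamma(X;B),
\]
these maps commuting with tensoring by bimodules in the variable $B$. Such a family has the form $M\mapsto\xi\otimes_CM$, where $\xi\in K^\Gamma(X;C^{\op})$ is the image of the regular bimodule.

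The class $\xi$ extends from an open subvariety. So the localization sequence shows that $X$ is good if some closed subvariety and its complement are good. By homotopy invariance, an equivariant vector bundle over a good variety is good. By Theorem~\ref{thm:input}(3), $X_e$ is good if $\Lambda(e)$ is of Clifford type. The next lemma contains the converse.

\begin{lemma}\label{lem:converse}
Let $T_1\subset Z_{I(V)}(e,h,f)$ be a torus of dimension at most one. Let $\Gamma'\subset\Gamma$ be the subgroup supported on some set of indices, and suppose that it centralizes $T_1$. If $X_e^{T_1}$ is a good $\Gamma'$-variety, then $\Lambda(e)$ is of Clifford type as a $\Gamma'$-algebra.
\end{lemma}

\begin{proof}
Let $q$ generate $X^*(T_1)$; if $T_1=1$, omit $q$ and take $\phi=1$ below. Let $\Delta$ be one of the graded division algebras of $\Lambda(e)$ for $\Gamma'$. By Lemma~\ref{lem:basic}, we may assume up to Morita equivalence that $T_1$ acts trivially on $\Lambda(e)$. Hence $K^{\Gamma'\times T_1}(X_e;B)$ maps onto $K^{\Gamma'}(B\otimes\Delta)[q^{\pm1}]$, naturally in $B$.

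Embed $X_e$ equivariantly in a projective space, and choose coordinates that are eigenvectors. The complement of $X_e^{T_1}$ is covered by invariant open sets, on each of which a ratio of coordinates is an invertible function of weight $\chi q^n$. Here $\chi$ is a character of $\Gamma'$ and $n\ne0$. So some product $\phi$ of elements $1-\chi q^n$ kills the cokernel of pushforward from $X_e^{T_1}$.

Take $B=\Delta^{\op}$. Since $X_e^{T_1}$ is good, we obtain an identity
\[
 \phi\cdot[\Delta]=\sum_i\pm q^{n_i}[M_i\otimes_{C_i}M_i']
\]
of classes of graded $\Delta$-bimodules. Here each $C_i$ is a Clifford-commutative graded division algebra, and $M_i,M_i'$ are simple graded bimodules. Take dimensions, divide by $\dim\Delta$, and reduce modulo $2$. The left side is nonzero in $\mathbb F_2[q^{\pm1}]$. So for some $i$ the integer
\[
 \frac{\dim M_i}{\dim\Delta}\cdot\frac{\dim M_i'}{\dim C_i}
\]
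is odd.

The bimodules $M_i$ and $M_i'$ are irreducible projective representations of finite $2$-groups. Both factors are therefore powers of $2$, and so both equal $1$. As $M_i$ and $M_i'$ are free over both $\Delta$ and $C_i$, it follows that $\dim\Delta=\dim C_i=\dim M_i$. A nonzero homogeneous element of $M_i$ now gives a graded isomorphism $\Delta\simeq C_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clifford}}
We use induction on $\dim V$. For $\dim V\leq1$ there is nothing to prove. If $T_1$ acts with weights $\pm1$ on a hyperbolic plane in some $U_j$ and trivially on the rest, then $X_e^{T_1}$ is a disjoint union of copies of $X_{e'}$. Here $e'$ is obtained by deleting two parts equal to $j$.

\smallskip\noindent\emph{Case 1: some nonzero $U_j$ is symplectic.}
Take such a torus $T_1\subset\Sp(U_j)$, and apply Lemma~\ref{lem:converse} with $\Gamma'=\Gamma$.

\smallskip\noindent\emph{Case 2: some run contains three indices, say $1,2,3$.}
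Let $\Gamma'$ be supported on $\{3,\dots,k\}$, and let $T_1=\SO_2$ act on the indices $1,2$. By Lemma~\ref{lem:converse}, $\Lambda(e)$ is of Clifford type for $\Gamma'$.

Let $\SO_3$ act on the indices $1,2,3$. The group $\SO_3\cdot\Gamma$ is the direct product of $\SO_3$ and a finite group. Let $Q\simeq\Mat_2(\C)$ be the even Clifford algebra on these three indices. It represents the only non-split extension of $\SO_3$. By Lemma~\ref{lem:basic}(3),
\[
 \Lambda(e)\sim B_0\times(B_1\otimes Q),
\]
where $\SO_3$ acts trivially on $B_0$ and $B_1$. The group $\Gamma'$ acts on $Q$ through a cyclic group, so $Q\sim\C$ for $\Gamma'$. Hence $B_0$ and $B_1$ are of Clifford type for $\Gamma'$.

Every degree of $B_i$ contains all or none of $1,2,3$. Thus its $\Gamma$-grading is recovered from its $\Gamma'$-grading by adjoining $\{1,2\}$ to the degrees that contain $3$. This preserves the parity of all intersections, so $B_i$ is of Clifford type for $\Gamma$. Finally, the degrees of $B_1$ meet those of $Q$ in sets of even size, so $B_1\otimes Q$ is of Clifford type too.

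\smallskip\noindent\emph{Case 3: every nonzero $U_j$ is orthogonal of dimension at most $2$.}
By Lemma~\ref{lem:converse} with $T_1=1$, it suffices to show that $X_e$ is good. We stratify it by the first line of the flag, as in \cite{DLP88}.

This line $\ell$ lies in $\ker e=\bigoplus_jv_j\otimes U_j$, where $v_j$ spans the kernel of $e$ in $V_j$. Let $j$ be minimal such that $\ell$ has a nonzero projection $\ell_0\subset U_j$. We stratify $X_e$ by $j$ and by whether $\ell_0$ is isotropic in $U_j$. If $j=1$, then $\ell_0$ must be isotropic. In a stratum, let $X^0$ be the locus where $\ell=v_j\otimes\ell_0$.

The line $\ell_0$ has a canonical complement in $U_j$: its orthogonal complement, or else the other isotropic line. Extend any $\varphi\in\Hom(\ell_0,\bigoplus_{j'>j}U_{j'})$ by zero on this complement. Tensor $\varphi$ with the embeddings $V_j\to V_{j'}$ that commute with $e$ and send $v_j$ to $v_{j'}$, and subtract the adjoint. We obtain a nilpotent element $x_\varphi$ of the Lie algebra that commutes with $e$. Its exponential carries $v_j\otimes\ell_0$ to the graph of $\varphi$. This identifies the stratum with an equivariant vector bundle over $X^0$. It remains to show that $X^0$ is good. Write $e'$ for the element induced by $e$ on $\ell^\perp/\ell$.

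\smallskip
(a) Let $\dim U_j=1$. Then $X^0=X_{e'}$, and $e'$ is obtained by replacing the part $j$ by $j-2$. The group $\Gamma$ acts through the diagonal group of $e'$, with one coordinate acting trivially if $j=2$. So $X^0$ is good by induction.

In the other two cases $\dim U_j=2$. Let $\{1,2\}$ be the corresponding run. We write $t$ for this subset as an element of $\Gamma$, and $\delta$ for it as a character.

\smallskip
(b) Let $\ell_0$ be isotropic. The parts $(j,j)$ become $(j-1,j-1)$, and the diagonal group $\Gamma'$ of $e'$ is supported on $\{3,\dots,k\}$. We have $X^0=\Gamma\times^{\langle t\rangle\times\Gamma'}X_{e'}$.

The element $t$ lies in the torus $\SO(U_j)$, which acts on $X_{e'}$ and commutes with $\Gamma'$. By Lemma~\ref{lem:basic} and induction, $\Lambda(e')\sim C$, where $C$ is Clifford-commutative and $t$ acts trivially. Thus
\[
 K^\Gamma(X^0;B)=K^\Gamma(B\otimes C\otimes C_\delta),
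\]
where $C_\delta=\C\times\C$ has degrees $\emptyset$ and $\delta$. The algebra $C\otimes C_\delta$ is Clifford-commutative, so $X^0$ is good.

\smallskip
(c) Let $\ell_0$ be non-isotropic. For the first coordinate line, $e'$ is obtained by replacing one part $j$ by $j-2$. By induction $\Lambda(e')\sim C$ for a Clifford-commutative $\Gamma$-algebra $C$.

The group $\Or(U_j)$ is transitive on non-isotropic lines, with diagonal stabilizer. Hence
\[
 X^0=(\SO(U_j)\times X_{e'})/\langle\tau\rangle,\qquad \tau(g,x)=(gt,tx),
\]
where $\Gamma$ acts on $\SO(U_j)$ by conjugation. The curve $\SO(U_j)$ is open in its completion $\mathbb P^1$. The group $\Gamma\times\langle\tau\rangle$ acts on $\mathbb P^1=\mathbb P(\C^2)$ through a Klein four-group. The algebra $Q=\End(\C^2)$ has anticommuting generators $\gamma_1,\gamma_2$ of degrees $\emptyset,\delta$, and $\tau$ negates both.

The projective bundle theorem and restriction from $\mathbb P^1\times X_{e'}$ give natural surjections
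\[
 K^{\Gamma\times\langle\tau\rangle}(B\otimes C')\longrightarrow K^\Gamma(X^0;B),
 \qquad C'=C\times(C\otimes Q).
\]
Here $\tau$ acts trivially on $B$ and acts on $C$ as $t$. The source is $K^\Gamma(B\otimes(C'\rtimes\langle\tau\rangle))$. The idempotents $(1\pm\tau)/2$ have trivial degree and sum to $1$. Each cuts out of $C'\rtimes\langle\tau\rangle$ a copy of the invariant algebra $C'^{\tau}$. It therefore suffices to check that $C'^{\tau}$ is Clifford-commutative.

This is clear for $C^\tau$. The algebra $(C\otimes Q)^\tau$ is spanned by the elements $x\otimes\gamma_1^a\gamma_2^b$, where $x$ has degree $\rho$ and $a+b\equiv|\rho\cap\delta|\pmod 2$. Such an element has degree $\rho+b\delta$, addition being symmetric difference. Two such elements commute up to the sign with exponent $|\rho\cap\rho'|+ab'+a'b$. Modulo $2$,
\[
 |(\rho+b\delta)\cap(\rho'+b'\delta)|\equiv|\rho\cap\rho'|+b'(a+b)+b(a'+b')\equiv|\rho\cap\rho'|+ab'+a'b,
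\]
as required. \qed

\section{The symplectic groups}\label{sec:symplectic}

\begin{proposition}\label{prop:sp}
Let $G=\Sp(V)$, and let $e$ have $k$ even parts.
\begin{enumerate}
\item If $k\leq2$, then \textup{(L1)} holds.
\item If $k\geq3$ and some even part is repeated, then \textup{(L3)} fails.
\item If $k\geq3$ and the even parts are distinct, then \textup{(L3)} holds and \textup{(L2)} fails.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition (G1) says that every $m_i\leq2$, and then $F'=\prod\Or_{m_i}$. If $k\leq2$, the group $F/F^\circ Z$ has order at most $2$. The only case with $T'\neq1$ is $F'=\Or_2$, where a reflection centralizes just $Z$ in $T'$. So (1) follows from Proposition~\ref{prop:sufficient}.

For (2), assume (G1), and let $p\geq1$ of the $m_i$ be equal to $2$. Let $s$ be a reflection in each factor $\Or_2$ and the identity in the other factors. Then $Z_{T'}(s)=\{\pm1\}^p$. The group $T'\cap\langle s\rangle Z$ has order $2$ if there is no factor $\Or_1$, and is trivial otherwise. Since $k\geq3$, condition (G2) fails. Now apply Proposition~\ref{prop:necessary}.

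In (3) we have $F=\Gamma\times\Fsp$. By Lemma~\ref{lem:basic} and Theorem~\ref{thm:clifford}, $\Lambda_e\sim C$, where $C$ is a product of Clifford-commutative graded division algebras and $\Fsp$ acts trivially. We use the cocycle that turns a group algebra into a Clifford algebra \cite{AM02}:
\[
 \sigma(\rho,\rho')=(-1)^{\#\{(i,i')\in\rho\times\rho'\,:\ i>i'\}}.
\]
The category of representations of $F$ is graded by the characters of $\Gamma$. So the bicharacter $\sigma$ defines a monoidal autoequivalence whose underlying functor is the identity. It carries $C$ to the algebra $C^\sigma$ with product $\sigma(\rho,\rho')xx'$.

For sets of even size we have $\sigma(\rho,\rho')\sigma(\rho',\rho)=(-1)^{|\rho\cap\rho'|}$. Hence $C^\sigma$ is commutative. Being a product of twisted group algebras, it is semisimple, so it is the algebra of functions on a finite $F$-set $Y'$. The autoequivalence identifies equivariant $C$-bimodules with equivariant $C^\sigma$-bimodules, compatibly with tensor products. By Theorem~\ref{thm:input}(1), this proves (L3).

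Suppose now that (L2) holds. In both $J_e$ and $K_F(Y\times Y)$, the bounded basis elements are those on which $\Fsp$ acts trivially. We count them. An orbit in $Y\times Y$ with stabilizer $H\times\Fsp$ contributes $|H|$ such elements to $K_F(Y\times Y)$. It contributes at most $|H|$ to $J_e$, with equality only if the corresponding extension of $H$ splits. The totals agree, so the orbits of the pairs $(y_0,y)$ show that (L1) holds.

Take $s=\{2\}$. The set $\{1,3\}$ is balanced in the list obtained by deleting the index $2$, so this character occurs in $H_*(\Be^s)$. It is not balanced in the full list, so it does not occur in $H_*(\Be)$. This contradicts Corollary~\ref{cor:test}.
\end{proof}

\section{The spin groups}\label{sec:spin}

Let $G=\Spin(V)$, and let $z$ generate the kernel of $G\to\SO(V)$. We have $F=\For\times\Fsp$, where $\For$ is the preimage of the determinant-one subgroup of $\prod\Or_{m_i}$. By Lemma~\ref{lem:basic}(2), all the extensions are pulled back from subgroups of $\For$.

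The parts $\mu_i$ are odd. So the preimage of $\SO_{m_i}$ is $\Spin_{m_i}$, and lifts of $s,t\in\Gamma^+$ have commutator $z^{|s\cap t|}$. We call $(m_1,\dots,m_r)$, taken up to order, the \emph{pattern} of $e$. The patterns in Theorem~\ref{thm:main}(3), including the empty one, are called \emph{admissible}.

\subsection{Admissible patterns}

\begin{proposition}\label{prop:spin-yes}
If the pattern is admissible, then \textup{(L1)} holds.
\end{proposition}

\begin{proof}
At most one $m_i$ exceeds $2$, so (G1) holds.

For the empty pattern and for $(m)$, $(m,1)$, $(2m,2)$ and $(2m,1,1)$, the group $F/F^\circ Z$ has order at most $2$. An element that acts nontrivially on $T'$ inverts it. In that situation the $2$-torsion of $T'$ comes from $Z$. It is generated by $z$ for $(2,1)$ and $(2,1,1)$, by a lift of $-1$ for $(2m,2)$ with $m\geq2$, and by both for $(2,2)$. So (G2) holds, and Proposition~\ref{prop:sufficient} applies.

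For $(1,1,1)$ and $(1,1,1,1)$ we have $T'=1$, and $F/F^\circ Z$ is a Klein four-group. By Proposition~\ref{prop:sufficient} only the case $F_y=F$ remains. The group $F'=\For$ is generated by $Z$ and two elements whose commutator is $z$ and whose squares lie in $Z$. The lifts of $Z$ are central. Hence the derived subgroup of the extension of $\For$ is generated by one commutator, of order at most $2$, which maps to $z\neq1$. By Lemma~\ref{lem:basic}(1), the extension splits.

\smallskip
Finally consider $(2,2,2)$. Let $T_1,T_2,T_3\subset\SO(V)$ be the three copies of $\SO_2$, and let $t_i\in\Gamma^+$ be the involution in $T_i$. Here $T'$ is the preimage of $T_1T_2T_3$.

An element $s$ acting nontrivially on $T'$ inverts two of the $T_i$, say $T_1$ and $T_2$. It does not commute with the lifts of $t_1$. So $Z_{T'}(s)$ is the preimage of $\langle t_1t_2\rangle T_3$, which equals $Z\,Z_{T'}(s)^\circ$. Thus (G2) holds. Since $F/F^\circ Z$ is a Klein four-group, again only the case $F_y=F$ remains.

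As $Z$ acts trivially on $\A$, the extension comes from an extension $\widetilde H$ of $H=T_1T_2T_3\Gamma^+$. Its commutator on $\Gamma^+$ descends to an alternating form $\psi$ on the $\mathbb F_2$-space $\overline\Gamma=\Gamma^+/\langle t_1t_2t_3\rangle$. The form $\omega(s,t)=|s\cap t|$ is nondegenerate on $\overline\Gamma$. Write $\psi(s,t)=\omega(ps,t)$, with $p$ self-adjoint.

In the graded division algebra attached to $y$, the operator of $s\in\Gamma^+$ has degree $ps$, up to complement. These operators commute according to $\psi$. Theorem~\ref{thm:clifford} therefore gives $\psi(s,t)=\omega(ps,pt)$, which means that $p^2=p$.

If $s\in\Gamma^+$ satisfies $\omega(s,t_i)=0$, then $s$ centralizes $T_i$. By Lemma~\ref{lem:basic}(3), its lifts centralize the preimage of $T_i$, so $\psi(t_i,s)=0$. Hence $pt_i=\epsilon_it_i$ for some $\epsilon_i\in\mathbb F_2$. The relation $t_1+t_2+t_3=0$ forces the $\epsilon_i$ to have a common value $\epsilon$. Now $p-\epsilon$ is a self-adjoint idempotent that kills the Lagrangian spanned by the $t_i$. Its image lies in that Lagrangian, so $p-\epsilon=0$.

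If $\epsilon=1$, multiply $\widetilde H$ by the class of the spin cover, whose pullback to $F$ is trivial. We may thus assume that the lifts of $\Gamma^+$ commute. Then $[\widetilde H,\widetilde H]$ is the product of three subgroups of the preimage of $T_1T_2T_3$. The $i$th consists of the commutators of lifts of $T_i$ with a lift of an element of $\Gamma^+$ that inverts $T_i$. It maps isomorphically onto $T_i$, because the commutator with a lift of $t_i$ is trivial. So $[\widetilde H,\widetilde H]$ maps isomorphically onto $T_1\times T_2\times T_3$, and $\widetilde H$ splits.
\end{proof}

\subsection{Inadmissible patterns}

\begin{proposition}\label{prop:two-runs}
If \textup{(L3)} holds and at least two runs have length greater than $1$, then the pattern is $(2m,2)$ or $(2,2,2)$.
\end{proposition}

\begin{proof}
Let $s\in\Gamma^+$, and choose a lift of it. The \emph{pieces} of a run $R$ are $R\cap s$ and $R\setminus s$. We say that $s$ \emph{cuts} $R$ if both pieces are nonempty. Taking determinants on all the pieces defines a homomorphism $\nu$ on $Z_F(s)$, trivial on $z$ and on $Z_F(s)^\circ$.

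Suppose that $s$ cuts $R$ and $R'$. Let $t_{R,R'}$ consist of one index from each of the four pieces. Its lifts lie in $Z_{F^\circ}(s)$. By \eqref{eq:star}, $\nu(t_{R,R'})$ is one of $\nu(1)$, $\nu(s)$, $\nu(-s)$ and $\nu(-1)$. Each of the first three is trivial on a piece of $R$. Hence $\nu(t_{R,R'})=\nu(-1)$.

Taking $|s|=2$, we conclude that every run has even length. We also conclude that no $s\in\Gamma^+$ cuts three runs, because $\nu(t_{R,R'})\neq\nu(t_{R,R''})$. This excludes four or more runs, and it excludes three runs unless all have length $2$. Finally, (G1) excludes two runs of length greater than $2$.
\end{proof}

The remaining inadmissible patterns are those in the following list, where $m\geq2$:
\begin{equation}\label{eq:remaining}
 (1^a),\ a\geq5;\qquad (m,1^a),\ m\text{ odd},\ a\geq2;\qquad (m,1^a),\ m\text{ even},\ a\geq3 .
\end{equation}

\begin{proposition}\label{prop:spin-no}
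For the patterns \eqref{eq:remaining}, statement \textup{(L1)} fails.
\end{proposition}

\begin{proof}
Let $R$ be the run of length $m$, if there is one, and let $i,i'\in R$ be distinct. We write $a,b,c$ for runs of length one. Up to reversing the order, the list of runs contains one of the following configurations of consecutive runs.
\[
\begin{array}{lll}
\text{Runs}&s&\rho\\ \hline
1,2,3,4,5&\{1,4\}&\{3,5\}\\
R,a,b,c\quad(m\text{ even})&\{i,b\}&\{a,c\}\\
a,R,b,c\quad(m\text{ even})&\{i,c\}&R\cup\{a,c\}\\
R,b,c\quad(m\text{ odd})&\{i,c\}&R\cup\{c\}\\
a,R,c\quad(m\text{ odd})&\{a,i,i',c\}&\{a,c\}
\end{array}
\]
In each row, $\rho\cap s$ is balanced in the sublist $s$, and $\rho\setminus s$ is balanced in the complementary sublist. The subgroup $\Gamma_s=\{t\in\Gamma^+:|t\cap s|\text{ even}\}$ lifts to $Z_F(s)$, and it follows that $\rho|_{\Gamma_s}$ occurs in $H_*(\Be^s)$.

The two extensions of this character to $\Gamma^+$ are $\rho$ and $\rho+s$. In every row, the numbers of odd and even indices in $\rho$ differ by $2$. The same holds for $\rho+s$ in the first row, and in the other rows $\rho+s$ is not a union of runs. So neither set, and neither complement, is balanced. By Corollary~\ref{cor:test}, (L1) fails.
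\end{proof}

\begin{proposition}\label{prop:rigid}
For the patterns \eqref{eq:remaining}, statement \textup{(L3)} implies \textup{(L1)}.
\end{proposition}

\begin{proof}
A central element of $\For$ maps to a union of runs that has even intersection with every element of $\Gamma^+$. Such a set is empty or is everything. Hence $Z(F)=Z\cdot Z(\Fsp)$. This group is finite, it fixes $Y$, and its lifts are central in every $\widetilde F_y$. Also $[F,F]\subset F^\circ\langle z\rangle$, so every $F_y$ is normal with commutative quotient.

For a diagonal block $J'$ of a based ring, let $\UU(J')$ be the group of functions $\epsilon$ from its basis to $\C^\times$ such that $\epsilon(b'')=\epsilon(b)\epsilon(b')$ whenever $b''$ occurs in $bb'$. For a reductive group $H$ we have $\UU(R(H))=Z(H)$, via central characters \cite{Mug04}.

\smallskip\noindent\emph{Step 1: two properties of $J_e$.}
Let $O$ be the orbit of $y$. First, \eqref{eq:bb} shows that
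\begin{equation}\label{eq:P}
 \text{$\UU(J_{y_0,y_0})=Z(F)$ is trivial on the constituents of $bb^*$, for all $b\in J_{y_0,O}$.}
\end{equation}
Second,
\begin{equation}\label{eq:upper}
 |\UU(J_{O,O})|\leq|Z(F)|\,[F:F_y].
\end{equation}
Indeed, $J_{O,O}$ is graded by $F/F_y$, with neutral component $R(F_y)$. An element $\epsilon$ restricts to some $\zeta\in Z(F_y)$. Moving a representation of $F_y$ past a basis element of degree $g$ conjugates it by $g$. So $\zeta$ is invariant under $F$, that is, $\zeta\in Z(F)$. If $\zeta=1$, then $\epsilon$ is constant on each graded component and is a character of $F/F_y$.

\smallskip\noindent\emph{Step 2: the stabilizers in $Y'$.}
Fix an isomorphism $J_e\simeq K_F(Y'\times Y')$. Let $F/H_0$ and $F/H$ be the orbits in $Y'$ that correspond to $y_0$ and $O$. Let $b$ be the trivial line bundle on the orbit of the base point in $F/H_0\times F/H$. Put $Z_0=Z(F)\cap H_0$.

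Each $\zeta\in Z_0$ acts by scalars on the basis elements of the diagonal block of $F/H_0$, and so defines an element of the group $\UU$ of that block. The fiber of $bb^*$ at the diagonal base point is $\C[H_0/(H_0\cap H)]$. Thus \eqref{eq:P} gives $Z_0\subset H$.

We claim that $z\in H_0$. If some $m_i\geq2$, this holds because $z\in F^\circ$. Otherwise $\For$ is finite and $k\geq5$. Then $\For$ has an irreducible representation $\pi$, nontrivial on $z$, of dimension at least $4$. The product $\pi\pi^*$ is a sum of at least $16$ invertible basis elements.

Suppose that $z\notin H_0$. Then $H_0=H_1\times\Fsp$, where $H_1$ is commutative and meets each of its conjugates in a subgroup of index at most $2$. Consider the ring homomorphism that sends a bundle on $F/H_0\times F/H_0$ to the sum of its ranks along a row. It is invariant under $*$ and takes the value $1$ on invertible basis elements, so its value on the image of $\pi$ is at least $4$. However, $\Fsp$ acts trivially on invertible elements, and hence on the image of $\pi$. That image is therefore a line bundle on one orbit, with value at most $2$. This contradiction proves the claim.

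It follows that $z\in H$, so $H_0$ and $H$ both contain $[F,F]$. Each character of $F/H_0$ now defines an element of $\UU$ for the block of $F/H_0$, through the supports of the bundles. The support of $bb^*$ contains $(H_0,gH_0)$ for all $g\in H$. So \eqref{eq:P} gives $H\subset H_0$.

\smallskip\noindent\emph{Step 3: comparison.}
Elements of $Z_0$ and characters of $F/H$ give $|Z_0|\,[F:H]$ distinct elements of $\UU$ for the block of $F/H$. By \eqref{eq:upper},
\[
 [F:F_y]\geq\frac{[F:H]}{[Z(F):Z_0]}\geq\frac{[F:H]}{[F:H_0]}=[H_0:H].
\]
On the other hand, $bb^*=\C[H_0/H]$ is a sum of $[H_0:H]$ invertible basis elements. Let $\pi$ be the representation of $\widetilde F_y$ that corresponds to $b$. Taking dimensions in \eqref{eq:bb} gives
\[
 [H_0:H]=[F:F_y](\dim\pi)^2.
\]
Hence $\dim\pi=1$, and $\widetilde F_y$ splits.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
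Suppose that $F=F^\circ Z$ and that (G1) holds. Then (G2) is automatic and $F$ fixes $Y$. Proposition~\ref{prop:sufficient} gives (L1), so $J_e\simeq\Mat_{|Y|}(R(F))$. The number of left cells is $|Y|$, which equals $\chi(\Be)$ by Proposition~\ref{prop:character}.

Conversely, suppose that $J_e\simeq\Mat_N(R(F))$. This is (L3) for a set with trivial action, so Proposition~\ref{prop:necessary} gives (G1). Every block of the matrix ring contains a basis element $b$ such that $bb^*$ is a summand of the identity. By \eqref{eq:bb}, $F_y=F$ for all $y$. Hence $F$ acts trivially on $H_*(\Be)\simeq\C[Y]$, and Lemma~\ref{lem:faithful} gives $F=F^\circ Z$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:weak}]
Recall that (L1) implies (L2), and (L2) implies (L3).

In type $A$ we have $F=F^\circ Z$, and $\Fd$ is a product of special linear groups. So (L1) holds by Proposition~\ref{prop:sufficient}.

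For the exceptional groups the three statements are equivalent, by Proposition~\ref{prop:exceptional}. They fail exactly for the eleven orbits of Table~\ref{tab:der} and the four orbits in the last row of Table~\ref{tab:torus}.

For the spin groups, (L1) holds for the admissible patterns by Proposition~\ref{prop:spin-yes}. For all other patterns (L3) fails, by Propositions~\ref{prop:two-runs}, \ref{prop:spin-no} and~\ref{prop:rigid}.

For the symplectic groups, both theorems follow from Proposition~\ref{prop:sp}.
\end{proof}

\end{document}
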